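\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\db}{\bar\partial}

\begin{document}

\title{Multiplier ideal sheaves and the second term of the K\"ahler-Ricci flow on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the potentials of the K\"ahler-Ricci flow on an arbitrary Fano manifold up to an error $o(\log t)$. After the known term of order $t$ there is a term of order $\log t$. It is independent of the initial metric and makes the second step of the Chen-Sun-Wang degeneration canonical. No semistability is assumed, and both degenerations may be singular. The result confines the multiplier ideal sheaves of the flow to a canonical linear system.
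\end{abstract}

\section{Introduction}

In \cite{Sano}, Sano computed the supports of the multiplier ideal sheaves of the K\"ahler-Ricci flow on a class of toric Fano manifolds. His method was to replace the flow by the one-parameter group generated by the soliton vector field. He expected that, on a Fano manifold without K\"ahler-Einstein metrics, the flow should produce an algebraic object analogous to the destabilizing subsheaves of a vector bundle. A general Fano manifold has no soliton, so one has to ask what replaces the one-parameter group.

We first fix notation. Let $X$ be a Fano manifold of dimension $n$. We write a metric on $-K_X$ as a weight $\varphi$, so that $e^{-\varphi}$ is a volume form and $\omega_\varphi=\sqrt{-1}\partial\db\varphi$. Let $\mu_\varphi$ and $\MA(\varphi)$ be the probability measures proportional to $e^{-\varphi}$ and $\omega_\varphi^n$. Put
\[
\cL(\varphi)=-\log\int_Xe^{-\varphi},\qquad \rho=\log\frac{\mu_\varphi}{\MA(\varphi)},\qquad H(\varphi)=\int_X\rho\,\mu_\varphi .
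\]
Along the normalized K\"ahler-Ricci flow, $H$ decreases to a constant $H_\infty=\inf H$ \cite{DS}. We write the flow as
\begin{equation}\label{eq:flow}
\dot\varphi_t=H_\infty-\rho .
\end{equation}
The sheaves of Rubinstein \cite{Rub}, which are those studied in \cite{Sano}, are the multiplier ideals $\mathcal I(\gamma\varphi_\infty)$. Here $\varphi_\infty$ is an $L^1$-limit of $\varphi_{t_j}-\varphi_0-\sup(\varphi_{t_j}-\varphi_0)$ with $t_j\to\infty$. Related sheaves were introduced earlier by Phong-Sesum-Sturm \cite{PSS}.

The flow converges to a K\"ahler-Ricci soliton on a $\mathbb Q$-Fano variety $Y$ \cite{Bam,CW}. Chen-Sun-Wang \cite{CSW} showed that $Y$ is reached in two steps, $X\rightsquigarrow W\rightsquigarrow Y$. The first step is canonical.

\begin{theorem}[\cite{CSW,HL}; see also \cite{BLXZ,DS}]\label{thm:first}
For $m$ sufficiently divisible there are a basis $s_i$ of $H^0(X,-mK_X)$ and real numbers $\lambda_i$ such that every solution of \eqref{eq:flow} satisfies
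$\varphi_t=\frac1m\log\sum e^{\lambda_it}|s_i|^2+o(t)$ uniformly on $X$. The weights $\lambda_i$ define the optimal degeneration $X\rightsquigarrow W$.
\end{theorem}

The second step is obtained in \cite{CSW} from an abstract slice argument, and it is pointed out there that it is not canonically defined. It cannot be seen in Theorem \ref{thm:first}. It does affect the multiplier ideal sheaves, which are sensitive to every unbounded term of $\varphi_t$.

Recently Lam \cite{Lam} found the complete asymptotics of the flow when $X$ is K-semistable, so that $W=X$, and $Y$ is smooth. They are given by the iterated logarithms predicted in \cite{HKKP,IN}. His proof compares the flow with the gradient flow of the convex Ding functional and uses a Kuranishi slice at $Y$. The first tool is lost when $X$ is K-unstable, and the second when $Y$ is singular. Our main result has neither restriction.

\begin{theorem}\label{thm:main}
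Let $X$ be any Fano manifold. For $m$ sufficiently divisible there are a basis $s_1,\dots,s_N$ of $H^0(X,-mK_X)$ and real numbers $\lambda_i,\kappa_i$ such that every solution of \eqref{eq:flow} satisfies
\[
\sup_X\Big|\varphi_t-\frac1m\log\sum_{i=1}^N e^{\lambda_it}\,t^{\kappa_i}|s_i|^2\Big|=o(\log t).
\]
The $\lambda_i$ define the optimal degeneration $X\rightsquigarrow W$. The $\kappa_i$ define an $\mathbb R$-test configuration of $W$ with central fibre $Y$, equivariant for the soliton vector field. It is trivial if and only if $W\cong Y$ equivariantly.
\end{theorem}

The weights $\kappa_i$ can be found without solving the flow. Consider the volume $\int_W|\xi|^{-2/m}$ of the Fubini-Study metric of an embedding $\xi$ of $W$. It tends to the corresponding volume of $Y$ as the embedded variety tends to $Y$. The $\kappa_i$ give the direction in which the volume and the Hilbert point converge fastest, for the $L^2$-norm weighted by the soliton. The precise statement is Proposition \ref{prop:nearest}.

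\begin{corollary}\label{cor:val}
For every nonzero $s\in H^0(X,-kmK_X)$ there are real numbers $\lambda(s),\kappa(s)$, independent of the initial metric, such that
\[
\sup_X|s|^2e^{-km\varphi_t}=e^{-\lambda(s)t}\,t^{-\kappa(s)+o(1)} .
\]
The pair $(\lambda,\kappa)$ is an $\Aut(X)$-invariant valuation on $\bigoplus_kH^0(X,-kmK_X)$, with values in the lexicographic $\mathbb R^2$. Its graded ring is the anticanonical ring $\bigoplus_kH^0(Y,-kmK_Y)$.
\end{corollary}

\begin{corollary}\label{cor:mis}
Let $F\subset H^0(X,-mK_X)$ be the subspace on which $(\lambda,\kappa)$ is maximal. For every limit $\varphi_\infty$ there is a nonzero subspace $F'\subset F$ such that $\mathcal I(\gamma\varphi_\infty)$ is the algebraic multiplier ideal $\mathcal J(\frac\gamma m\cdot|F'|)$ for all $\gamma>0$. If a compact group of automorphisms preserves the initial metric and acts irreducibly on $F$, then $F'=F$.
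\end{corollary}

\begin{remark}
We do not obtain the terms after $\log t$, and in the setting of \cite{Lam} the result there is more precise. For the same reason we do not prove in general that $F'$ is independent of the sequence $t_j$.
\end{remark}

Several ideas come from earlier work. Geodesic rays were attached to the flow by Darvas-He \cite{DH}. The duality between $H$ and the functional $\log\int e^{-u}\MA$ is used in \cite{DS,His}. Comparison with convex gradient flows on a symmetric space appears in \cite{CS,Lam}. Our analytic tools are Berndtsson's curvature formula \cite{B1} and Lempert's principle of least action \cite{Lem}.

The paper is organized as follows. In Section \ref{sec:limit} we attach to the flow a path $x_t$ in a symmetric space, and we define a convex function $g$ there. In Section \ref{sec:volume} we study the Hessian of $g$. In Section \ref{sec:ding} we construct a modified Ding functional on $X$, although $X$ carries no soliton vector field. We show that the flow does not move away from its almost minimizers. In Section \ref{sec:min} we construct almost minimizers wherever $g$ is small. Section \ref{sec:proof} proves the main theorem, and Section \ref{sec:mis} the corollaries.

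\section{The limit of the flow and the two-step degeneration}\label{sec:limit}

Let $\Box=\db^*\db$ on functions, with respect to $\omega_\varphi$ and $\mu_\varphi$. Futaki's identity $\|\db\nabla^{1,0}f\|^2=\|\Box f\|^2-\langle\Box f,f\rangle$ shows that the form
\[
\Gamma(f,f')=\int_X\langle\db f,\db f'\rangle\mu_\varphi-\mathrm{Cov}_{\mu_\varphi}(f,f')
\]
is nonnegative. Put $h=H-H_\infty$. Along the flow,
\[
\dot\cL=-h,\qquad \dot h=-\Gamma(\rho,\rho).
\]
The quantities $\rho,\nabla\rho,\Delta\rho$ and the Sobolev constant are bounded along the flow, uniformly over compact families of initial metrics \cite{ST,Zh}.

A \emph{frame} is a basis $\xi$ of $H^0(X,-mK_X)$, written as a column. It gives a point $X_\xi$ of the Hilbert scheme of $\mathbb P^{N-1}$, a weight $\FS(\xi)=\frac1m\log|\xi|^2$ and a measure $\nu_\xi=\mu_{\FS(\xi)}$. For a Hermitian matrix $A$ put
$\theta_A=\frac{d}{d\sigma}\big|_{0}\FS(e^{\sigma A}\xi)$.
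We fix one flow until Section \ref{ss:indep}, and let $\xi_t$ be an $L^2$-orthonormal frame for $\varphi_t$.

\begin{theorem}[\cite{CW}, {\cite[Sections 2 and 3]{CSW}}]\label{thm:csw}
For $m$ sufficiently divisible there is a $\mathbb Q$-Fano variety $Y\subset\mathbb P^{N-1}$, embedded by $|-mK_Y|$, with the following properties. It carries a K\"ahler-Ricci soliton with continuous weight $\varphi_Y$, whose vector field is generated by a Hermitian matrix $\Lambda$.
\begin{enumerate}
\item[(a)] The norms of $\xi_t$ and $\nabla\xi_t$ with respect to $\varphi_t$ are bounded, and so is $\osc(\varphi_t-\FS(\xi_t))$. After unitary changes of frame, $X_{\xi_t}\to Y$, and $\varphi_t-\FS(\xi_t)\to\varphi_Y-\FS$ uniformly up to constants. Moreover $H_\infty=H(\varphi_Y)$.
\item[(b)] The identity component $G$ of $\Aut(Y,\Lambda)$ is the complexification of $K=G\cap U(N)$, and $K$ preserves $\varphi_Y$.
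\item[(c)] There are a frame $\xi_*$ and matrices $A_j$ commuting with $\Lambda$ such that $\xi_j=(1+o(1))A_j\xi_*$ up to unitary matrices and scalars, and $A_{j+1}A_j^{-1}\to e^\Lambda$. The limit $W=\lim_{t\to\infty}e^{t\Lambda}X_{\xi_*}$ satisfies $A_jW\to Y$ up to unitary matrices commuting with $\Lambda$.
\end{enumerate}
\end{theorem}

We let $G$ act on $H^0(Y,-mK_Y)$ in the natural way and normalize $\Lambda\in\fg$ accordingly. For Hermitian $A\in\fg$, the vanishing of the modified Futaki invariant \cite{BWN} gives
\begin{equation}\label{eq:futaki}
\int_Y\theta_A\,\nu_Y=0,\qquad\int_Y\theta_Ae^{-\theta_\Lambda}\MA=0,\qquad\int_Ye^{-\theta_\Lambda}\MA=e^{-H_\infty}.
\end{equation}
These identities hold for $\FS$ and for any other $K$-invariant smooth weight. We give $K\backslash G$ the invariant metric $d$ defined by
\[
\|A\|^2=e^{H_\infty}\int_Y\theta_A^2e^{-\theta_\Lambda}\MA(\FS).
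\]
It is a Hadamard manifold. We write $o$ for the base point and $|x|=d(o,x)$.

The Hilbert scheme lies in the projectivization of a representation. In its $\Lambda$-fixed part choose a linear $G$-invariant slice $\mathsf S$, with origin $Y$, transverse to the orbit of the centralizer of $\Lambda$. Give $\mathsf S$ a $K$-invariant norm. Up to unitary matrices, (c) gives $A_jW=e^{B_j}z_j$, with $z_j\to0$ in $\mathsf S$ and $B_j\to0$ in a fixed complement of $\fg\oplus\mathbb C$. The points $z_j,z_{j+1}$ differ by a matrix tending to the identity. As $(B,z)\mapsto e^Bz$ is locally injective, that matrix lies in $G$ up to a scalar.

After changing $\xi_*$ we may therefore assume that $W=z_0$ is a small vector of $\mathsf S$ and that $z_j\in Gz_0$. For $x=Kg_0$ put
\[
z(x)=g_0z_0,\qquad\xi_{t,x}=e^{t\Lambda}g_0\xi_*,\qquad\chi_{t,x}=\FS(\xi_{t,x}).
\]
The first two are defined up to $K$. We obtain points $x_t$, constant between integer times, such that
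\begin{equation}\label{eq:xt}
\osc(\varphi_t-\chi_{t,x_t})\le C,\qquad|x_t|=o(t),\qquad z(x_t)\to0 .
\end{equation}
At integer times $\xi_t=(1+o(1))\xi_{t,x_t}$ up to unitary matrices and scalars.

The function $|z(x)|^2$ is convex. Fix small $r,\varepsilon_0>0$ and put $\cU=\{|z(x)|<r\}$. Call $(t,x)$ \emph{admissible} if $t$ is large, $x\in\cU$ and $|x|\le\varepsilon_0t$. This is a convex condition, and it implies that $X_{\xi_{t,x}}$ is within $Ce^{-\alpha t}$ of $z(x)$. Here and below $\alpha>0$ is a small constant. Constants are uniform over admissible pairs.

\begin{lemma}\label{lem:uniform}
Let $Z$ range over a small neighbourhood of $Y$ in the closure of the orbit of $X$.
\begin{enumerate}
\item[(i)] The integrals over $Z$ of a fixed smooth $2n$-form, and of a fixed smooth function against $\nu_Z$, are H\"older continuous in $Z$. Also $\nu_Z\ge c\MA(\FS)$.
\item[(ii)] If $Z$ is smooth and $u$ is $\omega_{\FS}$-psh on $Z$, then $\sup u\le\int u\MA(\FS)+C$.
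\end{enumerate}
\end{lemma}

\begin{proof}
(i) Over the normalized base this is a family of klt varieties in which $\mathcal O(1)$ is the relative $-mK$, up to a line bundle from the base. Let $\sigma$ be a homogeneous polynomial vanishing on the singular loci of the fibres but not on $Y$. For small $\epsilon$ the fibre integrals of $|\sigma|^{-\epsilon}$ against the local volume forms are bounded. Over a disc this follows from inversion of adjunction, by the computation of \cite[Section 4]{DGG}. In general, weak semistable reduction \cite{AK} makes the integrands monomial, so that boundedness can be tested on discs.

Hence the set $\{|\sigma|<\delta\}$ has mass $O(\delta^\alpha)$. Outside it, nearby fibres are graphs over each other with bounds polynomial in $1/\delta$, by the \L ojasiewicz inequality. This gives H\"older continuity. The last inequality holds because an ambient holomorphic $n$-form is a bounded multiple of a local generator of $K_Z$.

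(ii) Otherwise, for every size of the neighbourhood, there are counterexamples. So we find $Z_j\to Y$ and $u_j$ with $\sup u_j=0$ and $M_j=-\int u_j\MA\to\infty$. By Lelong's mean value inequality, $u_j/M_j\to0$ in $L^1$ on a small ball about the maximum point. The local limit of $u_j/M_j$ on the connected manifold $Y_{\rm reg}$ is psh and nonpositive, so it is zero.

Pull back by a generic projection to $\mathbb P^n$ a semipositive form whose top power is supported on a small generic ball. By the Chern-Levine-Nirenberg inequality, replacing $\MA$ by this measure changes $\int u_j$ by $O(1)$. Thus $M_j=o(M_j)$, which is absurd.
\end{proof}

\begin{lemma}\label{lem:limit}
From each $x\in\cU$ there is a unit speed ray along which $|z|\le|z(x)|e^{-\alpha\sigma}$. If a function $f$ on $\cU$ satisfies $|\nabla f|\lesssim|z|^\alpha$, then $|f-f_*|\lesssim|z|^\alpha$ for some constant $f_*$.
\end{lemma}

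\begin{proof}
Since $0\in\overline{Gz_0}$, the Hilbert-Mumford criterion gives the ray. The rate is uniform because only finitely many sets of weights occur. Along such a ray $f$ converges, and it changes by $O(|z(x)|^\alpha)$. On the segment joining two such rays at time $\sigma$, the function $|z|$ is exponentially small by convexity, and the length is $O(\sigma)$. So the limits agree.
\end{proof}

For a $\Lambda$-invariant $Z$, the number $\int\theta_\Lambda\nu_Z$ is a weight of the torus generated by $\Lambda$, evaluated on $\Lambda$. This number and the law of $\theta_\Lambda$ under $\MA(\FS)$ are constant in equivariant families. By \eqref{eq:futaki} and Lemma \ref{lem:uniform}, $\cL(\chi_{t,x})$ therefore converges exponentially as $t\to\infty$, and the gradient of the limit is $O(|z|^\alpha)$. Let $\cL_*$ be the constant of Lemma \ref{lem:limit} for this limit, and define
\begin{equation}\label{eq:g}
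g(x)=\lim_{t\to\infty}\cL(\chi_{t,x})-\cL_*,\qquad K_s=\{x\in\cU:\ g(x)+|z(x)|^2\le e^{-s}\}.
\end{equation}
By \cite{B1}, $g$ is convex. It tends to $0$ along the rays of Lemma \ref{lem:limit}, so $0\le g\lesssim|z|^\alpha$. For large $s$ the sets $K_s$ are closed, convex and nonempty.

\section{The volume of Fubini-Study metrics}\label{sec:volume}

Let $V$ be a smooth $(1,0)$ vector field. It acts on a section of $-kK_X$ by
\[
V\zeta=V^a\partial_a\zeta-k(\partial_aV^a)\zeta .
\]
Let $\zeta$ be a tuple of holomorphic sections of multiples of $-K_X$. Let $F$ be a smooth function, homogeneous in such a way that $F(\zeta)$ is a density on $X$.

\begin{lemma}\label{lem:identity}
Let $w_1,w_2$ be holomorphic tuples of the same type as $\zeta$. Let $V_1,V_2$ be vector fields and put $e_i=V_i\zeta-w_i$. Then $\int F_Iw_1^I=-\int F_Ie_1^I$, and
\[
\int_XF_{I\bar J}\,w_1^I\bar w_2^J=\int_XF_{I\bar J}\,e_1^I\bar e_2^J-\int_XF\,\partial_{\bar b}V_1^a\,\overline{\partial_{\bar a}V_2^b}.
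\]
\end{lemma}

\begin{proof}
By homogeneity $F_I(V_1\zeta)^I=\partial_a(V_1^aF)$, which gives the first formula. Similarly $F_{I\bar J}w_1^I\overline{(V_2\zeta)^J}=\partial_{\bar a}(\bar V_2^aF_Iw_1^I)$. So the left side of the second formula equals
\[
\int F_{I\bar J}e_1^I\bar e_2^J-\int F_{I\bar J}(V_1\zeta)^I\bar e_2^J=\int F_{I\bar J}e_1^I\bar e_2^J+\int F_{\bar J}V_1^a\,\overline{\partial_{\bar a}e_2^J}.
\]
Finally $F_{\bar J}\overline{\partial_{\bar a}e_2^J}=\partial_{\bar b}\big(F\,\overline{\partial_{\bar a}V_2^b}\big)$, and we integrate by parts.
\end{proof}

For a matrix $A$ let $Q_\xi(A)=\partial_\tau\partial_{\bar\tau}|_0\,\cL(\FS(\xi+\tau A\xi))$. This is a bounded Hermitian form that vanishes on scalars. For Hermitian $A$ it is a quarter of the second derivative along $e^{\sigma A}\xi$.

\begin{lemma}\label{lem:min}
For every K\"ahler form $\omega$ on $X$,
\[
Q_\xi(A)=\min_V\int_X\Big(\frac{|e^\perp|^2}{m|\xi|^2}+|\db V|^2_\omega\Big)\nu_\xi,\qquad e=V\xi-A\xi ,
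\]
where $e^\perp$ is the part of $e$ orthogonal to $\xi$. After adding a scalar to $A$, the minimum is attained with $e=e^\perp$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:identity} to $F=|\xi|^{-2/m}$. For any $V$ it gives
\[
Q_\xi(A)=\int\Big(\frac{|e^\perp|^2}{m|\xi|^2}+\partial_{\bar b}V^a\overline{\partial_{\bar a}V^b}\Big)\nu_\xi-\mathrm{Var}_{\nu_\xi}\frac{\langle e,\xi\rangle}{m|\xi|^2}.
\]
This proves that $Q_\xi(A)$ is at most the minimum. For any $\omega$, Berndtsson \cite[Section 3]{B1} constructs a $V$ such that $\langle e,\xi\rangle/|\xi|^2$ is constant and $\db V$ is symmetric with respect to $\omega$. For this $V$ we have equality.
\end{proof}

The freedom to choose $\omega$ is what allows $Y$ to be singular. We note two consequences. First, for matrices $g_0$ in a compact set,
\begin{equation}\label{eq:harnack}
Q_{g_0\xi}(g_0Ag_0^{-1})\lesssim Q_\xi(A).
\end{equation}
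Second, if a polynomial $P$ vanishes on $X_\xi$, then $dP(A\xi)=-dP(e)$. For $X_\xi$ near $Y$, the $L^2(\nu_\xi)$-norm on polynomials of fixed degree modulo the ideal is comparable to the quotient norm. Hence the velocity $A\cdot X_\xi$ of the Hilbert point satisfies
\begin{equation}\label{eq:hilb}
|A\cdot X_\xi|^2\lesssim Q_\xi(A).
\end{equation}

\begin{lemma}\label{lem:lip}
If $\dot\xi=B\xi$ and $A$ is a fixed matrix, then $\big|\frac d{dt}Q_\xi(A)^{1/2}\big|\lesssim|A|\,Q_\xi(B)^{1/2}$.
\end{lemma}

\begin{proof}
Let $F=|\xi|^{-2/m}$ and let $\mathbf A,\mathbf B$ be the linear holomorphic vector fields on $\mathbb C^N$ given by $A,B$. At the given time, normalize $A$ and $B$ as in Lemma \ref{lem:min}. Then $\int F$ is stationary, and
\[
Q_\xi(A)=-\int\mathbf A\bar{\mathbf A}F\Big/\int F .
\]
The normalized $A$ maximizes the right side among the matrices $A+c$, so the variation of the normalization contributes nothing. The derivative of $\int\mathbf A\bar{\mathbf A}F$ is $2\,\mathrm{Re}\int\mathbf B\bar{\mathbf A}(\mathbf AF)$. Apply Lemma \ref{lem:identity} to the function $\mathbf AF$, with the minimizing vector fields for $B$ and $A$. This bounds the derivative by $C|A|\,Q_\xi(A)^{1/2}Q_\xi(B)^{1/2}\int F$.
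\end{proof}

\begin{proposition}\label{prop:hess}
Put $\beta(t)=\big(\int_t^\infty(-\dot h)^{1/2}\big)^2+e^{-\alpha t}$, and assume it is finite. Then for large $t$,
\[
|z(x_t)|^2\lesssim\beta(t),\qquad|\mathrm{Hess}\,g|\lesssim\beta(t)\ \text{ on balls of bounded radius about }x_t .
\]
\end{proposition}

\begin{proof}
Take frames $\xi$ orthonormal for $\int|s|^2e^{-m\varphi_t}\mu_{\varphi_t}$, evolving by $\dot\xi=B\xi$ with $B$ Hermitian. They differ from $\xi_{t,x_t}$ by bounded matrices and scalars. Up to a scalar matrix, $B\xi=-\frac{m+1}2\Pi(\rho\xi)$, where $\Pi$ is the Bergman projection. We claim that
\[
Q_\xi(B)\lesssim\Gamma(\rho,\rho)=-\dot h .
\]

Let $u$ be the part of $\rho$ on which $\Box$ has eigenvalues in $[1,2]$, and let $V=\nabla^{1,0}u$. The squared norms of $\rho-H-u$, $\db V$ and $\Box u-u$ are all $O(\Gamma(\rho,\rho))$. We have
\[
V\xi=\nabla_V\xi+m(\Box u)\xi,\qquad\Pi(\nabla_V\xi)=\Pi((\Box u)\xi),\qquad\db(\nabla_V\xi+mu\xi)=\nabla_{\db V}\xi .
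\]
H\"ormander's estimate and Theorem \ref{thm:csw}(a) give $\|V\xi-(m+1)\Pi(u\xi)\|\lesssim\|\db V\|$. The claim now follows from Lemma \ref{lem:min} with $\omega=\omega_{\varphi_t}$.

Let $\mathfrak a$ be the Lie algebra of $\Aut(Y)$. Along a sequence of times, $X_\xi$ tends to a translate of $Y$, and $Q_\xi$ tends to zero on the corresponding conjugate of $\mathfrak a$. We integrate Lemma \ref{lem:lip} back to time $t$ and use \eqref{eq:harnack}. At the frame $\xi_{t,x_t}$ we obtain a subspace $\mathcal N$ of matrices modulo scalars, of dimension $\dim\mathfrak a$, on which $Q\lesssim\beta|\cdot|^2$.

Put $z=z(x_t)$. By \eqref{eq:hilb}, $|A'\cdot z|^2\lesssim\beta|A'|^2$ on $\mathcal N$, so $\mathcal N\to\mathfrak a$. Choose a $\Lambda$-invariant complement $\mathfrak m$ of $\mathfrak a\oplus\mathbb C$. For each unit $A\in\fg$ there is a bounded $B'\in\mathfrak m$ with $A+B'\in\mathcal N$.

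The point $z$ is fixed by $\Lambda$, so we may split $(A+B')\cdot z$ by $\Lambda$-weights. In weight zero, $A\cdot z$ is tangent to $\mathsf S$, while the contribution of $B'$ is transverse to it. In the other weights only $B'$ contributes. Hence $|B'|^2+|A\cdot z|^2\lesssim\beta$, and so $Q(A)\lesssim\beta$.

The closure of $Gz$ contains $0$, so $\max_A|A\cdot z|\gtrsim|z|$. This bounds $z$. By Lemma \ref{lem:uniform}, $4Q$ agrees with $\mathrm{Hess}\,g$ up to $O(e^{-\alpha t})$. Finally \eqref{eq:harnack} extends the bound to balls.
\end{proof}

\section{A modified Ding functional}\label{sec:ding}

For a bounded function $u$ at a smooth K\"ahler weight $\varphi$ put
\[
\Psi(u)=H_\infty+\log\int e^{-u}\MA(\varphi),\qquad P_u=\frac{e^{-u}\MA(\varphi)}{\int e^{-u}\MA(\varphi)} .
\]
Let $u$ and $u'$ be the initial and final velocities of the weak geodesic going from $\varphi$ to $\psi$ in time $\tau$. Its \emph{action} is $\mathcal A(\varphi,\psi;\tau)=\tau\Psi(u)=\tau\Psi(u')$. We use three facts.
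\begin{itemize}
\item By \cite[Theorems 1.1 and 1.2]{Lem}, $\mathcal A$ satisfies the triangle inequality, with the times added, and it is convex when an endpoint moves along a geodesic.
\item Chen's $\epsilon$-geodesics \cite{Ch} give, by integration by parts, the first variation
\begin{equation}\label{eq:variation}
\delta\mathcal A=\int\delta\varphi\,P_u-\int\delta\psi\,P_{u'}+\Big(\Psi(u)+\int uP_u\Big)\delta\tau .
\end{equation}
\item By the comparison principle, moving one endpoint by $R$ in the sup norm changes the velocity at the other endpoint by at most $R/\tau$.
\end{itemize}
Differential identities below are understood in integrated form. We write $\Ent(P|P')$ for the relative entropy. When the log-density is bounded, $\Ent(P|P')$ is comparable to its squared $L^2$-norm.

The path $\chi_{T,o}$ is a subgeodesic. So the initial velocities of the geodesics from $\varphi$ to $\chi_{T,o}$ in time $T$ are monotone in $T$, up to $O(1/T)$. They converge to a bounded function $v=v_\varphi$. Let
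\[
b(\varphi)=\lim_{T\to\infty}\big(\mathcal A(\varphi,\chi_{T,o};T)-\mathcal A(\varphi_0,\chi_{T,o};T)\big),\qquad\cD=\cL-b .
\]
The functional $b$ is increasing and convex along geodesics, with $\delta b=\int\delta\varphi\,P_v$. The functional $\cD$ is unchanged by adding constants. If $\Lambda=0$, then $\cD$ is the usual Ding functional up to a constant. In general it is a difference of two convex functionals.

The law of $v_\varphi$ under $\MA(\varphi)$ does not depend on $\varphi$, by the third fact above.

Call a smooth subgeodesic $\psi_t$ with bounded velocity \emph{$\epsilon$-straight} if $\dot\psi\le v+\epsilon$ and $\int(v-\dot\psi)\MA\le\epsilon$. Let $E$ be the Monge-Amp\`ere energy. We use repeatedly that a geodesic lies above a subgeodesic with the same ends, and that $E$ is affine on the former and convex on the latter. Consequently their velocities at the ends differ in $L^1$ by at most the increase of $\dot E$ along the subgeodesic.

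By Lemma \ref{lem:uniform}(i), the path $t\mapsto\chi_{t,x}$ is $Ce^{-\alpha t}$-straight on the admissible range. In particular the law of $v$ is that of $\theta_\Lambda$ on $Y$. Using \eqref{eq:futaki}, the convexity of $\cL$ and the boundedness of $\cL(\chi_{T,o})$, we obtain
\begin{equation}\label{eq:v}
\Psi(v)=0,\qquad\int vP_v=0,\qquad\int v\,\mu_\varphi\le0,\qquad\Ent(\mu_\varphi|P_v)\le h(\varphi).
\end{equation}
Along the flow $\dot b=\Ent(P_v|\mu)\ge0$, so $\dot\cD\le-h$.

A geodesic between two points of the path $\chi_{\cdot,x}$ exceeds that path by $O(1)$ in energy. By Lemma \ref{lem:uniform}(ii), it stays within $O(1)$ of the path in the sup norm.

Now suppose $\osc(\psi-\chi_{t_0,x})\le C$. Join $\psi$ to $\chi_{T,x}$ by an $\epsilon'$-geodesic, with $T$ large and then $\epsilon'$ small. On any given finite time interval this yields an $\epsilon$-straight path $\psi_t$, with $\epsilon$ as small as we like. It satisfies $\osc(\psi_t-\chi_{t,x})\le C'$, and by \eqref{eq:v} it satisfies $\cD(\psi_t)\le\cD(\psi)+O(\epsilon)$. We call it a \emph{straight path over $x$}. Errors that vanish with $\epsilon$, and the exponentially small errors for $\chi_{t,x}$, are suppressed below.

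Define
\[
q(\varphi,\psi;\tau)=\mathcal A(\varphi,\psi;\tau)-b(\varphi)+b(\psi),\qquad\Phi=\tau q .
\]
The quantity $\Phi$ will serve as half a squared distance. The function $q$ is unchanged by adding constants to either weight, and it satisfies the triangle inequality. Put $v=v_\varphi$ and $v'=v_\psi$. Convexity of $b$ at the two ends of the geodesic, together with \eqref{eq:v}, gives
\begin{equation}\label{eq:sandwich}
\tau\Ent(P_v|P_u)\le q\le\tau\Ent(P_{v'}|P_{u'}).
\end{equation}
Convexity of $\cL$ gives $\cL(\psi)-\cL(\varphi)\ge\tau\int u\mu_\varphi$, which can be rewritten as
\begin{equation}\label{eq:convex}
\tau\Ent(\mu_\varphi|P_u)\le\cD(\psi)-\cD(\varphi)+q+\tau h(\varphi).
\end{equation}

Suppose $\psi=\psi_{t+\tau}$ lies on a straight path over $y$, and $R=C+\osc(\varphi-\chi_{t,y})\le\tau$. The comparison principle shows that $u-v$ and $u'-v'$ have oscillation $O(R/\tau)$. For $u'-v'$ this holds up to a suppressed $L^1$-error. In particular
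\begin{equation}\label{eq:qbound}
q\lesssim R^2/\tau .
\end{equation}

\begin{proposition}\label{prop:evi}
Let $\psi_t$ be a straight path over $y$. Let $\tau(t)$ satisfy $0\le\dot\tau\le1$ and $\tau\ge R(t):=C+\osc(\varphi_t-\chi_{t,y})$. Then $\Phi(t)=\Phi(\varphi_t,\psi_{t+\tau};\tau)$ satisfies
\[
\dot\Phi\le\cD(\psi_{t+\tau})-\cD(\varphi_t)+C\tau h+CR\,\Phi/\tau^2 .
\]
\end{proposition}

\begin{proof}
Regard $q$ as a function of $t$ and $T=t+\tau$. By \eqref{eq:variation} and \eqref{eq:v},
\begin{equation}\label{eq:partials}
\partial_tq=\Ent(P_u|\mu)-\Ent(P_v|\mu),\qquad\partial_Tq=-\Ent(P_{u'}|P_{v'}).
\end{equation}
Exchanging the arguments in the last entropy changes it by a factor $1+O(R/\tau)$. So \eqref{eq:sandwich} gives $\tau\partial_Tq\le-(1-CR/\tau)q$. Therefore
\[
\dot\Phi=\dot\tau q+\tau\partial_tq+(1+\dot\tau)\tau\partial_Tq\le-q+CRq/\tau+\tau\partial_tq .
\]
For a probability measure $P$ we have
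\[
\Ent(P|\mu)-\Ent(\mu|P)=\int j\big(\log(P/\mu)\big)\mu,\qquad j(a)=ae^a+a-2(e^a-1),
\]
and $j'(a)=O(a^2)$. The function $\log(P_u/P_v)$ is $O(R/\tau)$, and its squared $L^2$-norm is $O(q/\tau)$ by \eqref{eq:sandwich}. The function $\log(P_v/\mu)$ is bounded, and its squared $L^2$-norm is $O(h)$ by \eqref{eq:v}. Hence
\[
\partial_tq\le\Ent(\mu|P_u)-\Ent(\mu|P_v)+C\frac R\tau\Big(h+\frac q\tau\Big).
\]
We drop the negative term and apply \eqref{eq:convex}.
\end{proof}

\begin{lemma}\label{lem:distance}
Let $(t,x)$ and $(t,y)$ be admissible, and put $d=d(x,y)$. Let $C(1+d)\le\tau\le4t$. If $\osc(\varphi-\chi_{t,x})\le C$ and $\psi_t$ is a straight path over $y$, then
\[
\sqrt{2\Phi(\varphi,\psi_{t+\tau};\tau)}=d+O\big(1+d\,(|z(x)|+|z(y)|)^\alpha+d^2/\tau\big).
\]
\end{lemma}

\begin{proof}
First take $\varphi=\chi_{t,x}$ and $\psi_t=\chi_{t,y}$. Let the Hermitian element $A\in\fg$ generate the segment from $x$ to $y$. The path $\FS(e^{\sigma(\Lambda+A/\tau)}\xi_{t,x})$, $0\le\sigma\le\tau$, is a subgeodesic joining the two endpoints. Put $\varrho=(|z(x)|+|z(y)|)^\alpha$. By Lemma \ref{lem:uniform}(i), $\dot E$ varies along this path by $O(\varrho d/\tau)$.

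So $u-v$ and $u'-v'$ agree with $\theta_A/\tau$ up to $O(\varrho d/\tau)$ in $L^1$. They are also $O((1+d)/\tau)$. Both entropies in \eqref{eq:sandwich} are therefore $\|A\|^2/2\tau^2$, within the stated error after decreasing $\alpha$.

By \eqref{eq:variation}, \eqref{eq:sandwich} and Pinsker's inequality, a change of the first argument satisfies
\[
|\delta\Phi|=\tau\Big|\int\delta\varphi\,(P_u-P_v)\Big|\lesssim\sqrt\Phi\,\osc\delta\varphi .
\]
So replacing $\chi_{t,x}$ by $\varphi$ changes $\sqrt\Phi$ by $O(1)$.

For the second argument put $T=t+\tau$ and $\tau_1=\tau/(2+d)$. By \eqref{eq:qbound}, both $q(\chi_{T-\tau_1,y},\psi_T;\tau_1)$ and $q(\psi_T,\chi_{T+\tau_1,y};\tau_1)$ are $O(1/\tau_1)$. The triangle inequality then bounds $\Phi$ above and below by its Fubini-Study value, up to $O(1+d)$.
\end{proof}

We also need a bound for the speed of $x_t$. Take the path $\chi_{\cdot,x_t}$ and fix $T=4t$. On $[t,2t]$, formula \eqref{eq:partials} gives
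\[
\partial_tq=\Ent(P_u|P_v)+\int\log(P_v/\mu)\,(P_u-P_v)\lesssim q/\tau+(qh/\tau)^{1/2}.
\]
Gronwall's inequality and Lemma \ref{lem:distance} yield
\begin{equation}\label{eq:speed}
d(x_t,x_{t'})\lesssim1+\int_t^{t'}h^{1/2},\qquad t\le t'\le2t .
\end{equation}

\section{Almost minimizers}\label{sec:min}

\begin{lemma}\label{lem:Dstar}
The limit $\cD_*=\lim_{t\to\infty}\cD(\varphi_t)$ is finite, and $\cD(\chi_{t,x})$ is bounded on admissible pairs. There is $R_0$ with the following property. Given $\epsilon>0$, for admissible $(t,x)$ with $t$ large and $z(x)$ small, there is $\psi$ with $|\psi-\chi_{t,x}|\le R_0$ and $\cD(\psi)\le\cD_*+\epsilon$.
\end{lemma}

\begin{proof}
By \cite{CGZ} and averaging over $K$, there is a smooth $K$-invariant function $w$ on $\mathbb P^{N-1}$ such that $\FS+w$ is strictly psh and is within $\epsilon/10$ of $\varphi_Y$ on $Y$. The paths $t\mapsto\chi_{t,x}+w$ are $Ce^{-\alpha t}$-straight, as before. So $P_v$ may be replaced by the ambient smooth form defined by their velocity.

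By \eqref{eq:futaki} and Lemma \ref{lem:uniform}(i), $\cD(\chi_{t,x}+w)$ converges exponentially as $t\to\infty$, to a function with gradient $O(|z|^\alpha)$. By Lemma \ref{lem:limit}, $\cD(\chi_{t,x}+w)$ has a finite limit as $t\to\infty$ and $z(x)\to0$. Taking $x=x_t$ and using Theorem \ref{thm:csw}(a), we see that this limit is within $\epsilon/2$ of $\cD_*$. The same argument with $w=0$ bounds $\cD(\chi_{t,x})$.
\end{proof}

\begin{proposition}\label{prop:competitor}
For every admissible $(t,x)$ there is a smooth K\"ahler weight $\psi$ with
\[
\osc(\psi-\chi_{t,x})\le C,\qquad\cD(\psi)\le\cD_*+C\big(g(x)+e^{-\alpha t}\big).
\]
\end{proposition}

\begin{proof}
We minimize a penalized and quantized version of $\cD$. We then show that the minimum, as a function of $\xi$, is no more convex than $C\,\cL\circ\FS$.

\emph{Step 1: quantization.} For a basis $\zeta$ of $H^0(X,-kK_X)$, whose dimension we denote by $N_k$, put
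\[
\psi_\zeta=\tfrac1k\log|\zeta|^2,\qquad p_\zeta=\sum\zeta_i\otimes\bar\zeta_i .
\]
For a weight $\psi$, let $p_k(\psi)$ be $p_\zeta$ for a basis orthonormal in $L^2(e^{-k\psi})$. Set
\[
b_k(\zeta)=T\log\frac1{N_k}\mathrm{tr}\big(p_\zeta\,p_k(\chi_{T,o})^{-1}\big)^{1/kT}+TH_\infty-\mathcal A(\varphi_0,\chi_{T,o};T).
\]
This is increasing in $p_\zeta$. It is psh in $\zeta$, being a symmetric convex function of logarithms of singular values.

By Berndtsson's theorem on spectral measures \cite{B2}, we can let $T=T_k\to\infty$ so slowly that $b_k(p_k(\psi))\to b(\psi)$ for a countable dense set of smooth K\"ahler weights. By monotonicity the convergence then holds for all of them.

Let $M$ be a smooth convex function with $M(a)=a$ for $a\ge-R_0$ and $M$ constant for $a\le-R_0-2$. Let $\Theta\ge0$ be smooth, zero for $a\le R_0$ and equal to $a^2$ for large $a$. For an admissible frame $\xi$, write $\chi=\FS(\xi)$ and $f=\psi_\zeta-\chi$. Define
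\[
F_k(\xi)=\min_\zeta\Big\{\cL\big(\chi+M(f)\big)+\int\Theta(f)\,\nu_\xi-b_k(\zeta)\Big\},
\]
where the minimum is over $p_\zeta\ge e^{-k(R_0+3)}p_k(\chi)$. Throughout, $k$ is large depending on a compact set of frames.

We have $b_k(\zeta)\le b(\chi)+\sup f+o(1)$. By Lemma \ref{lem:uniform}, the quantity being minimized is thus at least $\cD(\chi)+c(\sup f)_+^2-C$. The choice $p_\zeta=p_k(\chi)$ gives $\cD(\chi)+o(1)$. So the minimum exists, $|F_k|\le C$, and $\sup f\le C$ at a minimizer. The constraint gives $f\ge-C$.

The constraint is not active at a minimizer. Otherwise there is a section $s$ of unit $L^2(e^{-k\chi})$-norm whose squared norm in the basis $\zeta$ is at least $e^{k(R_0+3)}$. Adding a small multiple of $s\otimes\bar s$ to $p_\zeta$ increases $b_k$ at a rate $\gtrsim e^{k(R_0+3)}/(kN_k)$. The other two terms only see the set $\{f\ge-R_0-2\}$, so they change at a rate $O(k^Ce^{k(R_0+2)})$. This contradicts minimality.

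\emph{Step 2: the second variation.} Let $\zeta$ be a minimizer and $A$ a matrix. We construct a matrix $B$ such that, along $(\zeta+\tau B\zeta,\xi+\tau A\xi)$, the quantity being minimized has $\partial_\tau\partial_{\bar\tau}\le CQ_\xi(A)$ at $\tau=0$, with $C$ independent of $k$.

For a small fixed $\epsilon_1$, the weight $\phi=\frac12(\psi_\zeta+\chi)+\epsilon_1e^f$ is within $O(1)$ of $\chi$. Its curvature satisfies
\[
\omega_\phi\gtrsim\omega_{\psi_\zeta}+\omega_\chi+\sqrt{-1}\,\partial f\wedge\db f .
\]
Apply Lemma \ref{lem:min} with $\omega=\omega_\phi$. After adding a scalar to $A$, which does not affect $F_k$, we get $V$ with $e_\xi=V\xi-A\xi$ orthogonal to $\xi$ and
\[
\|e_\xi\|^2+\|\db V\|^2\lesssim Q_\xi(A).
\]
All norms in this step are in $L^2(\nu_\xi)$, with $\xi$ and $\zeta$ normalized pointwise to unit length.

The bundle $\zeta^*T\mathbb P^{N_k-1}$ is Nakano semipositive. Apply H\"ormander's estimate to $\db\,d\zeta(V)=d\zeta(\db V)$, with weight $\phi$ on $-K_X$. It corrects $d\zeta(V)$ to a holomorphic section, with an error of squared norm $O(k\|\db V\|^2)$. Since $H^1(X,\mathcal O)=0$, that section is induced by a matrix $B$. So $e_\zeta=V\zeta-B\zeta$ satisfies
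\[
\|e_\zeta^\perp\|^2/k\lesssim Q_\xi(A).
\]

It remains to bound $a=\langle e_\zeta,\zeta\rangle/(k|\zeta|^2)$. As $e_\xi\perp\xi$, we have
\[
a=V(f)-\frac{\langle B\zeta,\zeta\rangle}{k|\zeta|^2}+\frac{\langle A\xi,\xi\rangle}{m|\xi|^2},\qquad
\partial_{\bar b}a=(\partial_{\bar b}V^c)f_c+\frac{\langle e_\zeta^\perp,\partial_b\zeta\rangle}{k|\zeta|^2}-\frac{\langle e_\xi,\partial_b\xi\rangle}{m|\xi|^2}.
\]
By the lower bound for $\omega_\phi$, we get $\|\db a\|^2\lesssim Q_\xi(A)$. After adding a scalar to $B$, H\"ormander's estimate gives $\|a\|^2\lesssim Q_\xi(A)$.

Now let $I=\int\mathsf G(f)e^{-\chi}$ with $\mathsf G$ smooth, and normalize $\int e^{-\chi}=1$. Lemma \ref{lem:identity}, applied to the tuple $(\zeta,\xi)$, gives
\[
|\partial_\tau I|^2+|\partial_\tau\partial_{\bar\tau}I|\lesssim\|e_\zeta^\perp\|^2/k+\|a\|^2+\|e_\xi\|^2+\|\db V\|^2\lesssim Q_\xi(A).
\]
The first two terms in the definition of $F_k$ are smooth functions of three such integrals, and $-b_k$ is plurisuperharmonic. This proves the claim.

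Hence $F_k-C\,\cL\circ\FS$ is superharmonic along $e^{\tau A}\xi$. For Hermitian $A$ it does not depend on $\mathrm{Im}\,\tau$, so it is concave along admissible geodesics.

\emph{Step 3: conclusion.} Let $x(\sigma)$ be the ray of Lemma \ref{lem:limit} from $x$. Consider the admissible geodesic $(t+\sigma/\varepsilon_0,x(\sigma))$. Along it, $\cL\circ\FS$ goes from $\cL_*+g(x)+O(e^{-\alpha t})$ to $\cL_*$. By Lemma \ref{lem:Dstar}, $\limsup_kF_k\le\cD_*+\epsilon$ at a large time $\sigma_1$.

Apply concavity at the times $0<\sigma_1<\sigma_2$, use $|F_k|\le C$, and let $\sigma_2\to\infty$. We find
\[
\limsup_kF_k(\xi_{t,x})\le\cD_*+C(g(x)+e^{-\alpha t}).
\]
Along a subsequence, the minimizing weights $\psi_\zeta$ converge in $L^1$ to a bounded psh weight $\psi'$. The weight $\tilde\psi=\chi+M(\psi'-\chi)$ is psh and satisfies $\tilde\psi\ge\psi'$. Choose a smooth K\"ahler weight $\psi>\tilde\psi$, within $O(1)$ of $\chi$, with $\cL(\psi)\le\cL(\tilde\psi)+e^{-\alpha t}$. By Hartogs' lemma $\psi_\zeta\le\psi$ for large $k$, so $\limsup b_k(\zeta)\le b(\psi)$. Thus $\cD(\psi)\le\limsup F_k+e^{-\alpha t}$.
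\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The rate of convergence}

Put $e(t)=\cD(\varphi_t)-\cD_*\ge0$, so that $\dot e\le-h$.

\begin{proposition}\label{prop:rate}
For large $T$,
\[
\int_0^Te\lesssim\log^2T,\qquad h(T)\lesssim\frac{\log^2T}{T^2},\qquad|x_T|\lesssim\log T,\qquad x_T\in K_{\log T-C\log\log T}.
\]
\end{proposition}

\begin{proof}
Let $S=\log T$. By Lemma \ref{lem:limit} there is $y\in K_S$ with $|y|\lesssim S$. Proposition \ref{prop:competitor} gives a straight path over $y$, starting at a time $t_0=CS$, on which $\cD\le\cD_*+C/T$.

Take $\tau=\epsilon t+C'S$, with $\epsilon$ small and $C'$ large. Since $R\lesssim S+|x_t|$, Proposition \ref{prop:evi} applies and gives
\begin{equation}\label{eq:gronwall}
\frac d{dt}(\Phi+C\tau e)\le\frac CT-\frac e2+\frac{CR}{\tau^2}\Phi,\qquad\Phi(t_0)\lesssim S^2 .
\end{equation}
As $|x_t|=o(t)$, the Gronwall factor is $T^{o(1)}$. Hence
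\begin{equation}\label{eq:weak}
\Phi(T)+\int_0^Te\le T^{o(1)} .
\end{equation}
By Lemma \ref{lem:distance}, $|x_T|\le T^{o(1)}$. With this bound the Gronwall factor in \eqref{eq:gronwall} is $O(1)$. Repeating the argument gives $\Phi(T)+\int_0^Te\lesssim S^2$ and $|x_T|\lesssim S$. Since $e$ and $h$ decrease, $e(T)\lesssim S^2/T$ and $h(T)\lesssim S^2/T^2$.

Cauchy-Schwarz on dyadic intervals now gives $\int_T^\infty(-\dot h)^{1/2}\lesssim S/\sqrt T$. By Proposition \ref{prop:hess}, $|z(x_t)|^2$ and $\mathrm{Hess}\,g$ near $x_t$ are $O(\log^2t/t)$. By \eqref{eq:speed}, the path $x_{t'}$, $t\le t'\le2t$, is covered by a chain of $O(\log t)$ steps of bounded length. Both $g$ and $\nabla g$ tend to zero as $z\to0$. Integrating twice along these chains gives $g(x_T)\lesssim S^4/T$.
\end{proof}

From now on write $x(s)=x_{e^s}$. We have $\int_0^Tth\,dt\le\int_0^Te$. So \eqref{eq:speed} and Cauchy-Schwarz show that, for any subdivision $s_j$ of $[1,S]$ with steps at least $1$,
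\begin{equation}\label{eq:length}
\sum_jd(x(s_j),x(s_{j+1}))\lesssim S^{3/2}.
\end{equation}

\begin{lemma}\label{lem:fejer}
Let $s$ be large and $s\le s'\le s^2$. Let $y\in K_{s'}$ with $|y|\lesssim s'$. Then
\[
d(x(s'),y)\le d(x(s),y)+C .
\]
\end{lemma}

\begin{proof}
Proposition \ref{prop:competitor} gives a straight path over $y$, starting at time $Cs'\le e^s$, on which $\cD\le\cD_*+Ce^{-s'}$. Use Proposition \ref{prop:evi} on $[e^s,e^{s'}]$ with $\tau=t^{3/4}$. Here $R\lesssim s'$ and $\Phi\lesssim s'^2$. So each of the terms $e^{-s'}$, $\tau h$ and $R\Phi/\tau^2$ has bounded integral, and $\Phi$ increases by $O(1)$. By Proposition \ref{prop:rate}, the error in Lemma \ref{lem:distance} is $O(1)$ at both ends.
\end{proof}

If $z_0=0$, then $g=0$ and $o\in K_s$ for all $s$. Lemma \ref{lem:fejer} gives $|x(S)|\le|x(\sqrt S)|+C=o(S)$, and we put $\eta=0$. In the next two subsections we assume $z_0\ne0$.

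\subsection{The nearest points of the sublevel sets}

Let $y(s)$ be the point of $K_s$ nearest to $o$. Then $|y(s)|\asymp s$, by Lemma \ref{lem:limit} and the bound $|z(x)|\ge ce^{-C|x|}$.

\begin{proposition}\label{prop:nearest}
There is a nonzero Hermitian $\eta\in\fg$ with $d(y(s),Ke^{s\eta})=o(s)$. Moreover, uniformly for $s^{1/4}\le\ell\le s^{1/2}$,
\begin{equation}\label{eq:straight}
|y(s+\ell)|-|y(s)|=\|\eta\|\ell+o(\ell),\qquad d(y(s),y(s+\ell))=\|\eta\|\ell+o(\ell).
\end{equation}
\end{proposition}

\begin{proof}
Parametric integrals of semialgebraic functions are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ \cite{CM,vdDM}. Hence $g$ and the curve $y(s)$ are definable. Choose a definable Cartan decomposition $y(s)=Ke^{a(s)}k(s)$, with $a(s)$ diagonal and $k(s)\in K$.

Definable functions of one variable are eventually smooth and monotone. So $a'(s)$ tends to a limit $a_*\ne0$, and each $|a_p(s)-a_q(s)|$ is eventually increasing or bounded. This gives the first estimate in \eqref{eq:straight}, with $\|a_*\|$ in place of $\|\eta\|$.

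Since $K_s$ is convex and contains $y(s')$ for $s'\ge s$,
\[
d(y(s),y(s'))^2\le|y(s')|^2-|y(s)|^2\lesssim s(s'-s)\qquad(s\le s'\le2s).
\]
Let $0\le\ell\le\sqrt s$. Divide $[s,s+\ell]$ into $J\le s^2$ steps of length at most $1/s$. Consecutive points $y(s_j)$ are then at bounded distance. So the unitary matrices $k_j=k(s_{j+1})k(s_j)^{-1}$ satisfy
\[
|(k_j)_{pq}|\lesssim e^{-|a_p(s)-a_q(s)|}.
\]

Expand the $(p,q)$ entry of their product as a sum over paths of indices, and decompose each path at its successive last exits. Each resulting term has at most $N$ factors $(k_j)_{p'q'}$, which form a chain from $q$ to $p$. Its other factors are diagonal entries of products of compressions of unitary matrices, so they have modulus at most $1$. There are $O(J^N)$ terms. The entry is therefore $O(J^Ne^{-|a_p(s)-a_q(s)|})$. It follows that
\[
d(y(s),y(s+\ell))\le\|a(s+\ell)-a(s)\|+C\log s .
\]
With the triangle inequality, this gives the second estimate in \eqref{eq:straight}.

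It also shows that $d(y(j),y(j+1))=o(j)$, while $a(j)/j\to a_*$. By Kaimanovich's criterion \cite{Kai}, these two conditions imply that $y(j)$ is within $o(j)$ of a geodesic ray $Ke^{j\eta}$, with $\eta$ conjugate to $a_*$.
\end{proof}

\subsection{The flow follows the nearest points}

Let $S$ be large. Divide $[\sqrt S,S]$ at points $s_j$ into steps of length $\ell=(1-o(1))S^{1/4}\le S^{1/4}$. Put $r_j=d(x(s_j),y(s_j))$. For a fixed $j$ write
\[
x=x(s_j),\qquad x'=x(s_{j+1}),\qquad p=y(s_j),\qquad p'=y(s_{j+1}).
\]
We combine three inequalities. Lemma \ref{lem:fejer} gives
\[
r_{j+1}^2\le d(x,p')^2+Cr_{j+1}.
\]
The quadrilateral inequality of nonpositive curvature gives
\[
d(x,p')^2\le r_j^2+r_{j+1}^2-d(x',p)^2+2\,d(x,x')\,d(p,p').
\]

For the third, Proposition \ref{prop:rate} shows that the segment from $p'$ to $x'$ lies in $K_{s_{j+1}-C\log S}$. By \eqref{eq:straight}, all its points are at distance at least $\|\eta\|\ell-o(\ell)$ from $p$, while $d(p,p')=\|\eta\|\ell+o(\ell)$. Apply the comparison inequality at the point a fraction $\vartheta$ of the way from $p'$ to $x'$. It gives
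\[
(1-\vartheta)r_{j+1}^2\le d(x',p)^2+o(\ell^2)/\vartheta .
\]

Take $\vartheta=\ell/4S$ and add the three inequalities:
\[
r_{j+1}^2\le r_j^2+\frac\ell{4S}r_{j+1}^2+Cr_{j+1}+C\ell\,d(x,x')+o(\ell S).
\]
There are at most $S/\ell$ steps, and $r_0\lesssim\sqrt S$. Summing and using \eqref{eq:length}, we find that $r_{\max}=\max_jr_j$ satisfies
\[
r_{\max}^2\le CS+\tfrac14r_{\max}^2+CS^{3/4}r_{\max}+CS^{7/4}+o(S^2).
\]
So $r_{\max}=o(S)$. In both cases $z_0=0$ and $z_0\neq0$ we have proved
\begin{equation}\label{eq:final}
d\big(x_t,Ke^{(\log t)\eta}\big)=o(\log t).
\end{equation}

The matrices $\Lambda$ and $\eta$ commute. After a unitary change of $\xi_*=(s_i)$ they are diagonal, with entries $\lambda_i/2$ and $\kappa_i/2$. By \eqref{eq:xt} and \eqref{eq:final}, the difference in Theorem \ref{thm:main} has oscillation $o(\log t)$. Both $\cL(\chi_{t,x_t})$ and $\cL(\varphi_t)=\cL(\varphi_0)-\int_0^th$ are bounded, which controls the additive constant.

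We have $|z(Ke^{s\eta})|\le e^{-s/2+o(s)}$, so $\eta$ degenerates $W$ to $Y$. Finally $\eta=0$ exactly when $z_0=0$. This happens exactly when $W\cong Y$ equivariantly, because a nonzero $z_0$ with $0\in\overline{Gz_0}$ has a stabilizer of smaller dimension. Theorem \ref{thm:main} is proved for the flow that we fixed.

\subsection{Independence of the initial metric}\label{ss:indep}

To finish the proof it suffices to show the following.

\begin{lemma}
Any two solutions of \eqref{eq:flow} differ by $O(1)$.
\end{lemma}

\begin{proof}
We keep $\cD$ and the straight paths attached to the fixed flow. Apply \eqref{eq:convex} and \eqref{eq:qbound} to $\varphi_t$ and the straight path over $o$ issuing from an arbitrary $\psi$, with $\tau=t$. This gives $\cD(\varphi_t)-\cD(\psi)\lesssim\log^2t/t$. So $\cD_*=\inf\cD$, and $e\ge0$ along every flow.

By Theorem \ref{thm:first}, every flow satisfies $\osc(\varphi_t-\chi_{t,o})=o(t)$. The proof of \eqref{eq:weak} used only this bound and Perelman's estimates. So for every flow $h\lesssim t^{-3/2}$ and $\int(-\dot h)^{1/2}dt<\infty$. These estimates hold on any time interval $[0,T]$, with constants depending only on those two inputs.

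Join the two initial weights by a segment, and let $\varphi^\sigma_t$ be the corresponding flows. The function $u=\partial_\sigma\varphi^\sigma_t$ solves $\dot u=\Delta u+u$ up to a function of time. Normalizing $\int u\mu=0$, we compute
\[
\frac d{dt}\int u^2\mu=-2\Gamma(u,u)-\mathrm{Re}\,\Gamma(u^2,\rho).
\]
By Cauchy-Schwarz,
\[
|\Gamma(u^2,\rho)|\lesssim\|u\|_\infty\big(\Gamma(u,u)+\|u\|_2^2\big)^{1/2}(-\dot h)^{1/2}.
\]
Moser iteration gives $\|u(t)\|_\infty\lesssim\|u(t-1)\|_2$. So the running maximum of $\int u^2\mu$ has logarithmic derivative $O\big((-\dot h)^{1/2}-\dot h\big)$. Hence $\osc u$ is bounded in terms of $\int(-\dot h)^{1/2}$.

Fix $\sigma_0$. As long as the flows with $|\sigma-\sigma_0|\le\delta$ stay within oscillation $1$ of $\varphi^{\sigma_0}_t$, all these constants are uniform. The flows then stay within $C\delta$ of $\varphi^{\sigma_0}_t$. For small $\delta$ this persists for all time. By compactness of the segment, the difference of the two given flows has bounded oscillation. Since $\cL$ is bounded along each of them, the difference is bounded.
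\end{proof}

\section{Multiplier ideal sheaves and an example}\label{sec:mis}

\begin{proof}[Proof of Corollary \ref{cor:val}]
The frames $\xi(t)=e^{t\Lambda+(\log t)\eta}\xi_*$ satisfy $X_{\xi(t)}\to Y$. So the sup norm of $\FS(\xi(t))$ on $H^0(X,-kmK_X)$ is uniformly comparable to the quotient of the Hermitian norm on $\mathrm{Sym}^k\mathbb C^N$. There the monomials in the $s_i$ are orthogonal, with squared norms comparable to $e^{-\lambda t}t^{-\kappa}$ for the sums of the corresponding weights.

By Theorem \ref{thm:main} the stated asymptotics hold, and $(\lambda,\kappa)$ is the quotient of the lexicographic monomial filtration. Its graded ring is defined by the initial ideal of $X$, taken first for $\Lambda$ and then for $\eta$. This is the ideal of $Y$. As $Y$ is integral, $(\lambda,\kappa)$ is a valuation. It is $\Aut(X)$-invariant because automorphisms send flows to flows.
\end{proof}

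\begin{proof}[Proof of Corollary \ref{cor:mis}]
By Corollary \ref{cor:val} the space $F$ is intrinsic, so we may take the given flow as the fixed one. Let $p_t=\sum_i\xi_{t,i}\otimes\bar\xi_{t,i}$ for the orthonormal frame $\xi_t$. Pass to a subsequence along which $p_{t_j}/\|p_{t_j}\|$ converges, and let $F'$ be the range of the limit. By Theorem \ref{thm:csw}(a),
\[
\varphi_\infty=\frac1m\log\sum|s'_i|^2-\varphi_0+O(1)
\]
for a basis $s_i'$ of $F'$. This identifies the multiplier ideals.

By \eqref{eq:final}, up to a scalar, $p_t$ lies between $t^{-o(1)}$ and $t^{o(1)}$ times $\sum e^{\lambda_it}t^{\kappa_i}s_i\otimes\bar s_i$. Hence the limit vanishes on the annihilator of $F$, so $F'\subset F$. A compact group preserving the initial metric preserves every $p_t$, and therefore preserves $F'$.
\end{proof}

\begin{example}
Let $X$ be the blow up of $\mathbb P^2$ at a point, with exceptional curve $C_0$. It carries a soliton, so $\kappa=0$. In each degree, $\lambda$ is an increasing affine function of the order of vanishing along $C_0$. The system $|F|$ has fixed part $2mC_0$ and is otherwise free. The group $U(2)$ acts irreducibly on $F\cong\mathrm{Sym}^{3m}\mathbb C^2$, up to a character. So for a $U(2)$-invariant initial metric,
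\[
\mathcal I(\gamma\varphi_\infty)=\mathcal O_X(-\lfloor2\gamma\rfloor C_0).
\]
This agrees with the support found in \cite{Sano}. On the product of $X$ with a K-semistable Fano manifold that is not K\"ahler-Einstein, both $\lambda$ and $\kappa$ are nontrivial.
\end{example}

\end{document}
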